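\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{example}{Example}[section]
\newcommand{\CR}{\mathcal{CR}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbf H}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\LC}{LC}
\DeclareMathOperator{\Cu}{Cu}

\begin{document}

\title{\bf Conley's theorem for group actions:\\ stably finite crossed products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Pimsner proved that the crossed product of a compact metric space by a
homeomorphism is stably finite exactly when every point is chain
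recurrent. In this paper, the corresponding problem is solved for all
countable exact groups $G$ which satisfy the Baum--Connes conjecture with
coefficients, in particular for all hyperbolic groups. We define chain
recurrence for an action of $G$ on a compact metric space $X$, and prove
that $C(X)\rtimes_rG$ is stably finite if and only if every point is
chain recurrent. No assumption on minimality, freeness or dimension is
made. By summing countably many elementary Lyapunov fields, we construct
a complete Lyapunov field whose divergence vanishes exactly on the
largest closed invariant set with stably finite crossed product. For free
groups, stable finiteness turns out to be equivalent to residual
finiteness of the action. The criterion is also extended to locally
compact spaces.
\end{abstract}

\section{Introduction and main result}

A unital $C^*$-algebra is {\em stably finite} if every isometry in every
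matrix algebra over it is unitary. In \cite{Pim}, Pimsner found that for
the crossed product by a homeomorphism this property is decided by the
chain recurrence of Conley \cite{Con}. His result contains the following
statement.

\begin{theorem}\label{pimsner}{\bf (Pimsner).}
Let $\Z$ act on a compact metric space $X$. Then $C(X)\rtimes\Z$ is
stably finite if and only if every point of $X$ is chain recurrent.
\end{theorem}

The proof has two halves. If some point is not chain recurrent, then there
is a nontrivial attractor, and its trapping region produces a nonunitary
isometry. If all points are chain recurrent, then periodic pseudo-orbits
produce finite-dimensional models of the crossed product. It is a natural
problem to find, for other groups $G$, the condition on the action which
is equivalent to stable finiteness of $C(X)\rtimes_rG$. Neither half of
the proof carries over. The crossed product can be infinite although no
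element of $G$ has a nontrivial attractor (Example \ref{vortex}), and an
action with a faithful invariant measure need not be approximable by
actions on finite sets, as aperiodic subshifts of finite type show.

For minimal actions the condition is the existence of an invariant
probability measure; this follows from \cite{BH}. For minimal actions on
the Cantor set, and for minimal ample groupoids, it was expressed as the
absence of positive coboundaries by B\"onicke and Li \cite{BL} and by
Rainone and Sims \cite{RSi}. Without minimality, Kerr and Nowak \cite{KN}
proved that an action of a free group on a zero-dimensional space is
residually finite if and only if the crossed product is MF. Rainone
\cite{Rai} showed that this is equivalent to stable finiteness, and
Rainone and Schafhauser \cite{RSc} treated actions of free groups on ASH
algebras of real rank zero. In connection with Voiculescu's question
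\cite{Voi} about a $\Z^2$-version of Pimsner's work, Lin \cite{Lin}
treated $\Z^d$-actions which have an invariant probability measure of full
support. We know of no published criterion for general non-minimal actions
of, say, a surface group on the Cantor set, or of a free group of rank two
on a space of positive dimension. In this paper we give one criterion
which covers all these cases.

\begin{definition}\label{chain}
Let a countable group $G$ act on a compact metric space $(X,d_X)$. Let
$\epsilon>0$ and let $F\subset G$ be a finite set containing $1$. An
{\em $\epsilon$-$F$-chain} is a finite family of points $x_j\in X$ and
maps $z_j:F\to X$, $j\in J$, such that:\\
(1) $d_X(z_j(g),gx_j)<\epsilon$ for all $j\in J$ and $g\in F$;\\
(2) for each $s\in F$ there is a permutation $\sigma_s$ of $J$ with
\[
z_{\sigma_s(j)}(g)=z_j(gs)\quad\text{whenever } j\in J \text{ and } g,gs\in F.
\]
A point $x$ is {\em chain recurrent} if, for all $\epsilon$ and $F$, it is
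one of the points $x_j$ of some $\epsilon$-$F$-chain. The set of these
points is denoted by $\CR(X)$.
\end{definition}

The permutations need not satisfy the relations of $G$. The relations
enter only through the exact agreement of the maps $z_j$ on overlaps. For
$G=\Z$ this is Conley's notion. Indeed, a sufficiently fine periodic
pseudo-orbit $(x_j)$ gives the chain $z_j(g)=x_{j+g}$, and conversely the
points $z_j(0)$ along a cycle of $\sigma_1$ form a periodic pseudo-orbit.
Our main result is the following.

\begin{theorem}\label{main}
Assume $G$ is a countable exact group acting on a compact metric space
$X$.\\
(i) If $C(X)\rtimes_rG$ is stably finite, then $\CR(X)=X$.\\
(ii) If $G$ satisfies the Baum--Connes conjecture with coefficients and
$\CR(X)=X$, then $C(X)\rtimes_rG$ is stably finite.
\end{theorem}

Both hypotheses on $G$ hold for all exact a-T-menable groups \cite{HK},
including amenable groups and free groups, and for all hyperbolic groups
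\cite{Laf}, including those with property (T); see \cite{BO} for
exactness. We do not know whether (ii) holds for every exact group.
Combining Theorem \ref{main} with the construction in Section 3, we obtain
a form of Conley's decomposition theorem for crossed products.

\begin{theorem}\label{decomp}{\bf (Conley decomposition for crossed products).}
Let $G$ be as in Theorem \ref{main}(ii), acting on a compact metric space
$X$. There are continuous functions $L_s:X\to\R$, $s\in G$, with
$\sum_s\|L_s\|<\infty$, such that
\[
\dv L(x):=\sum_{s\in G}\big(L_s(x)-L_s(sx)\big)
\]
is zero on $\CR(X)$ and positive outside $\CR(X)$. The set $\CR(X)$ is the
largest closed invariant subset of $X$ whose reduced crossed product is
stably finite.
\end{theorem}

Our scheme for constructing $L$ is the one of Conley, in the form used by
Liu \cite{Liu} for
random dynamical systems. One describes the chain recurrent set by a
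countable family of attractors, attaches a Lyapunov function to each, and
adds these functions. Here attractors are replaced by locally constant
Lyapunov fields on a zero-dimensional extension of $X$. For Theorem
\ref{main}, we show that each
nontrivial field produces an infinite projection, and that every infinite
projection is detected by such a field.

Several other ideas are borrowed. Linear conditions like (2) are used in
tiling theory \cite{CGG}. The relation between infinite projections and
the index map of an ideal goes back to Spielberg \cite{Spi}. Lemma
\ref{trace} is a version of the $L^2$-index theorem \cite{Ati}, in the
spirit of the proofs of gap labelling such as \cite{KP}. Lemma
\ref{descent} resembles Takens' acyclicity theorem \cite{Tak}.

\section{Preliminaries}

Throughout, $G$ is a countable group and a {\em $G$-space} is locally
compact, Hausdorff and second countable. For a $G$-space $T$ we put
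$A(T)=C_0(T)\rtimes_rG$. We write $u_g$ for the canonical unitaries and
$E:A(T)\to C_0(T)$ for the faithful conditional expectation. If $G$ is
exact, then $A(T)$ is exact, and $A(O)$ is the kernel of
$A(T)\to A(T\setminus O)$ for every open invariant set $O$ \cite{KW}. For
zero-dimensional $T$, let $\LC(T)$ be the space of locally constant,
compactly supported functions $T\to\Q$. A {\em coboundary} is a finite sum
of functions $\varphi-\varphi\circ s$ with $\varphi\in\LC(T)$, $s\in G$.

A {\em Radon trace} on $A(T)$ is a lower semicontinuous trace $\tau$ which
is finite on $C_c(T)_+$. It restricts to an invariant Radon measure
$\mu_\tau$ on $T$. Conversely, each invariant Radon measure $\mu$ gives
the Radon trace $\mu\circ E$. A Radon trace is bounded on the hereditary
subalgebras $\overline{bA(T)b}$, $b\in C_c(T)_+$. Since $A(T)$ is their
inductive limit, $\tau$ induces a map $\tau_*:K_0(A(T))\to\R$.

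We use the following facts about the Cuntz semigroup.

\begin{proposition}\label{cuntz}
(i) If $I$ is exact, every functional $\lambda$ on $\Cu(I)$ has the form
$\lambda[a]=\lim_m\tau(a^{1/m})$ for a lower semicontinuous trace $\tau$
on $I$ {\rm(\cite{ERS}, \cite{Haa}, \cite[Remark 2.29(i)]{BK})}.\\
(ii) Let $x'\ll x$ and $y$ be in $\Cu(I)$, and let $l\ge1$. If
$(l+1)\lambda(x)\le l\lambda(y)$ for all functionals $\lambda$, then
$kx'\le ky$ for some $k\ge1$ {\rm(\cite[Proposition 2.2.6]{Rob}, applied
to $(l+1)x$ and $ly$)}.\\
(iii) A projection $p$ with $[p]+[a]\le[p]$ for some positive $a\ne0$ is
infinite {\rm(\cite[Lemma 3.1]{KR})}.
\end{proposition}

Next we recall a concrete form of the assembly map. Let $BG$ be a
countable simplicial model of the classifying space, with universal cover
$EG$. Let $Z\subset BG$ be a finite connected subcomplex, and let
$\tilde Z$ be its preimage in $EG$. Embed $Z$ in some $\R^{2n}$, $n\ge1$,
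with an open regular neighborhood $U$, and let $\tilde U\to U$ be the
induced $G$-covering. For a $G$-space $T$ put $T_U=(\tilde U\times T)/G$.

Choose a finite open cover $U_1,\dots,U_k$ of $U$ with sections
$\gamma_a:U_a\to\tilde U$, and smooth real functions $\chi_a$ supported in
$U_a$ with $\sum\chi_a^2=1$. Write $\gamma_a=g_{ab}\gamma_b$ on
$U_a\cap U_b$. The maps $g_{ab}$ are locally constant, and
$g_{ab}g_{bc}=g_{ac}$. The formula
\begin{equation}\label{j}
\iota(\varphi)(v)=\big[\chi_a(v)\chi_b(v)\,\varphi(\gamma_a(v),\cdot)\,
u_{g_{ab}(v)}\big]_{a,b},\qquad v\in U,
\end{equation}
defines a $*$-homomorphism $\iota:C_0(T_U)\to C_0(\R^{2n},M_k(A(T)))$.
Together with Bott periodicity it gives a map
\[
\Theta:K^0(T_U)\to K_0(A(T)).
\]
This map is natural for inclusions of open invariant sets and for
pull-back by proper equivariant maps. Let $D\subset U_1$ be an open ball
with Bott class $\beta$, and regard $D\times T$ as an open subset of
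$T_U$. On $C_0(D\times T)$ the map $\iota$ is the corner embedding
conjugated by the isometry $(\chi_au_{g_{a1}})_a$. Hence
\begin{equation}\label{ball}
\Theta(\beta\times[p])=[p]\quad\text{for every projection $p$ over }C_0(T).
\end{equation}

\begin{proposition}\label{BC}
Assume $G$ satisfies the Baum--Connes conjecture with coefficients. Let
$T$ be a zero-dimensional $G$-space on which all finite subgroups act
freely, and let $O\subset T$ be open and invariant. If
$\kappa\in K_0(A(O))$ vanishes in $K_0(A(T))$, then for some $Z$ we have
$\kappa=\Theta\xi$, where $\xi\in K^0(O_U)$ vanishes in $K^0(T_U)$.
\end{proposition}
\noindent{\bf Proof.} Poincar\'e duality identifies $K^0(T_U)$ naturally
with $KK^G(C_0(\tilde Z),C_0(T))$, and it identifies $\Theta$ with the
assembly map on this group; see \cite[Sections 4 and 6]{Kas} and
\cite{Lan}. The limit over $Z$ is the equivariant $K$-homology of $EG$
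with coefficients in $C_0(T)$. We claim that the map from $EG$ to the
classifying space $\underline EG$ for proper actions is an isomorphism in
this theory. By induction over the cells of $\underline EG$, it is enough
to check this for the map $EH\to{\rm pt}$, where $H<G$ is finite. The
group $H$ has a clopen fundamental domain $T_0$ in $T$, so both sides
equal $K_*(C_0(T_0))$. Thus the limit over $Z$ maps isomorphically onto
$K_0(A(T))$. The same holds for $O$, and the proposition follows.
\hfill$\square$

\medskip
Finally, let $\mathcal G$ be an equivariant sheaf of $\Q$-vector spaces on
$T$. We denote by $\HH_i(T,\mathcal G)$ the homology of the total complex
(formed with direct sums)
\[
C_*(EG)\otimes_GR\Gamma_c(T,\mathcal G),
\]
where $R\Gamma_c$ is computed by the Godement resolution. We omit
$\mathcal G$ when it is the constant sheaf $\Q$. Replacing $EG$ by
$\tilde Z$ gives groups $\HH_i^Z$, whose limit over $Z$ is $\HH_i$. We use
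three standard facts; see \cite{Bre} for the sheaf theory and \cite{BC}
for these groups.

\smallskip\noindent
(H1) The groups $\HH_i$ have long exact sequences for short exact
sequences of sheaves, and hence for open invariant subsets. The filtration
by skeleta gives a convergent spectral sequence
$H_p(G,H^r_c(T,\mathcal G))\Rightarrow\HH_{p-r}(T,\mathcal G)$. In
particular, $\HH_i$ commutes with direct limits of sheaves.

\smallskip\noindent
(H2) Poincar\'e duality on $U$ gives a natural isomorphism
$\HH^Z_0(T)\cong H_c^{2n}(T_U;\Q)$. The Chern character identifies the
latter group with a natural direct summand of $K^0(T_U)\otimes\Q$.

\smallskip\noindent
(H3) If $T$ is zero-dimensional, then $\HH_0(T)$ is $\LC(T)$ modulo
coboundaries. The class of an integer valued function $f\ge0$ corresponds
under (H2) to $\beta\times[p_f]$, where
$p_f={\rm diag}(1_{\{f\ge1\}},1_{\{f\ge2\}},\dots)$.

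\section{Complete Lyapunov field}

In this section $G$ is any countable group and $X$ is a compact metric
$G$-space. Fix a continuous surjection $q:C\to X$, where $C$ is compact,
metrizable and zero-dimensional. Put
\[
Y=\{y\in C^G\mid q(y_g)=g\,q(y_1)\text{ for all }g\in G\},\qquad
(sy)_g=y_{gs},\qquad\pi(y)=q(y_1).
\]
Then $Y$ is a compact zero-dimensional $G$-space, $\pi$ is an equivariant
surjection, and
\begin{equation}\label{fibre}
\pi^{-1}(x)=\prod_{g\in G}q^{-1}(gx).
\end{equation}
Thus the coordinates in a fibre can be chosen independently. Given a
finite clopen partition $\mathcal P$ of $C$ and a finite set $F\subset G$,
the {\em pattern} of $y$ is the element $w\in\mathcal P^F$ with
$y_g\in w(g)$ for $g\in F$. Every function in $\LC(Y)$ depends only on the
pattern, for suitable $\mathcal P$ and $F$.

\begin{definition}
A {\em Lyapunov field} is a family $h=(h_s)_{s\in G}$ in $\LC(Y)$, with
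only finitely many nonzero members, such that
$\dv h:=\sum_s(h_s-h_s\circ s)\ge0$.
\end{definition}

There are only countably many Lyapunov fields. Their divergences are the
nonnegative coboundaries, and this class is closed under sums and
translations.

\begin{lemma}\label{flux}
Let $h$ be a Lyapunov field, $f=\dv h$ and $K=\pi(\{f>0\})$. There is a
finite set $\Lambda\subset G$ such that
$f_\Lambda:=\sum_{g\in\Lambda}f\circ g$ is positive on $\pi^{-1}(K)$. The
set $O=GK$ is open, and every compact subset of $O$ is covered by finitely
many translates of $K$.
\end{lemma}
\noindent{\bf Proof.} Let $W\ni1$ be a finite set such that all $h_s$ and
$h_s\circ s$ depend only on the coordinates in $W$. Put
$\Lambda=W^{-1}W$. Assume $f(y)>0$ and $\pi(y')=\pi(y)$. By (\ref{fibre})
there is $y''\in Y$ which agrees with $y$ on $W$ and with $y'$ outside
$W$. For each $s$, the function $g\mapsto h_s(gy'')-h_s(gy')$ has finite
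support, so its sum over $G$ is unchanged when $g$ is replaced by $sg$.
Hence $\sum_g\big(f(gy'')-f(gy')\big)=0$. The terms with $g\notin\Lambda$
vanish, and therefore
\[
f_\Lambda(y')=f_\Lambda(y'')\ge f(y'')=f(y)>0.
\]
The open set $X\setminus\pi(\{f_\Lambda=0\})$ thus contains $K$, and it is
contained in $\Lambda^{-1}K$. This gives the remaining assertions.
\hfill$\square$

\begin{lemma}\label{near}
Given $\mathcal P$, a finite set $F\subset G$ and a closed set
$X'\subset X$, there is $\epsilon>0$ with the following property. If
$x\in X'$, $w\in\mathcal P^F$ and ${\rm dist}(gx,q(w(g)))<\epsilon$ for
all $g\in F$, then $w$ is the pattern of a point of $\pi^{-1}(X')$.
\end{lemma}
\noindent{\bf Proof.} There are finitely many $w$. For each of them, the
function $x\mapsto\max_{g\in F}{\rm dist}(gx,q(w(g)))$ on $X'$ either has
a positive lower bound or has a zero. Over a zero, (\ref{fibre}) provides
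a point with pattern $w$. \hfill$\square$

\medskip
The next theorem replaces the description of the chain recurrent set by
attractors.

\begin{theorem}\label{char}
We have $\pi^{-1}(\CR(X))=\bigcap_h\{\dv h=0\}$, where $h$ runs over all
Lyapunov fields. In particular, $\CR(X)$ is closed and invariant, and
$\CR(X)=X$ if and only if every nonnegative coboundary on $Y$ is zero.
\end{theorem}
\noindent{\bf Proof.} Assume first that $\dv h(y)>0$ for some $h$, and let
$x=\pi(y)$. By Lemma \ref{flux} we may change $h$ so that $\dv h>0$ on all
of $\pi^{-1}(x)$. Let $S=\{s\mid h_s\ne0\}$, and let all $h_s$ depend only
on the $\mathcal P$-pattern on a finite set $F_0\ni1$. Put
$F=F_0\cup F_0S$, and take $\epsilon$ from Lemma \ref{near} for both
$X'=X$ and $X'=\{x\}$.

Suppose that $x=x_{j_0}$ for some $\epsilon$-$F$-chain. Fix a section
$\varsigma$ of $q$, and let $w_j(g)$ be the member of $\mathcal P$
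containing $\varsigma(z_j(g))$. Each $w_j$ is the pattern of some
$y^j\in Y$, and we can take $\pi(y^{j_0})=x$. Condition (2) gives
$h_s(y^{\sigma_s(j)})=h_s(sy^j)$ for $s\in S$. Hence
$\sum_j\dv h(y^j)=0$. This is impossible, since all terms are nonnegative
and one is positive. Thus $x\notin\CR(X)$.

Now assume that $\dv h(y)=0$ for all $h$, and let $\epsilon$ and $F$ be
given. Choose $\mathcal P$ with ${\rm diam}\,q(P)<\epsilon$ for
$P\in\mathcal P$. Let $V\subset\mathcal P^F$ be the set of patterns
occurring in $Y$, and let $w_0$ be the pattern of $y$. For $s\in F$ put
$F_s=\{g\in F\mid gs\in F\}$, and define $a_s,b_s:V\to\mathcal P^{F_s}$ by
$a_s(w)(g)=w(g)$ and $b_s(w)(g)=w(gs)$. By Farkas' lemma one of the
following holds:

\smallskip\noindent
(a) there is $\nu:V\to\Z_{\ge0}$ with $\nu(w_0)>0$ and
$(a_s)_*\nu=(b_s)_*\nu$ for all $s\in F$;\\
(b) there are $H_s:\mathcal P^{F_s}\to\Q$ such that
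$\sum_s(H_s\circ a_s-H_s\circ b_s)$ is nonnegative on $V$ and positive at
$w_0$.

\smallskip\noindent
In case (b) the functions $H_s$ define a Lyapunov field with $\dv h(y)>0$.
So (a) holds. List the patterns as $(w_j)_{j\in J}$, with multiplicities
$\nu$. There are permutations $\sigma_s$ with
$a_s(w_{\sigma_s(j)})=b_s(w_j)$. Let $x_j$ be the image under $\pi$ of a
point with pattern $w_j$, using the point $y$ for $w_0$. Choose a point
$x_P\in q(P)$ for each $P\in\mathcal P$, and put $z_j(g)=x_{w_j(g)}$. This
is an $\epsilon$-$F$-chain through $\pi(y)$. \hfill$\square$

\begin{corollary}\label{internal}
Every point of $\CR(X)$ is chain recurrent for the action restricted to
$\CR(X)$.
\end{corollary}
\noindent{\bf Proof.} The set $R=\pi^{-1}(\CR(X))$ is the space $Y$
associated with $\CR(X)$ and the restriction of $q$. Let $f\ge0$ be a
coboundary on $R$, and extend it to a coboundary $\tilde f$ on $Y$. The
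compact set $\{\tilde f<0\}$ is disjoint from $R$. By Theorem \ref{char},
a finite sum $f'$ of divergences of Lyapunov fields is positive on it. For
large $m$, the coboundary $\tilde f+mf'$ is nonnegative, so it vanishes on
$R$. Since $f'$ also vanishes on $R$, we get $f=0$. Now apply Theorem
\ref{char} to $\CR(X)$. \hfill$\square$

\begin{theorem}\label{complete}{\bf (complete Lyapunov field).}
There are continuous functions $L_s:X\to\R$ with $\sum_s\|L_s\|<\infty$
such that $\dv L=0$ on $\CR(X)$ and $\dv L>0$ outside $\CR(X)$.
\end{theorem}
\noindent{\bf Proof.} Fix a Lyapunov field and let $f,K,\Lambda,O$ be as
in Lemma \ref{flux}. Write $f_\Lambda=\dv h$, and choose
$\mathcal P,F_0,F$ for $h$ as in the proof of Theorem \ref{char}. Regard
$h_s$ as a function on $\mathcal P^{F_0}$, equal to zero on the patterns
which do not occur. Take $\epsilon$ from Lemma \ref{near} for the three
sets $X$, $K$ and $X\setminus O$. Let $(\psi_P)_{P\in\mathcal P}$ be a
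partition of unity on $X$ subordinate to the $\epsilon$-neighborhoods of
the sets $q(P)$. Put
\[
l_s(x)=\sum_{w\in\mathcal P^{F_0}}h_s(w)\prod_{g\in F_0}\psi_{w(g)}(gx).
\]
Then $\dv l(x)$ is the average of the values of $f_\Lambda$ on the
patterns $w\in\mathcal P^F$, with weights
$\prod_{g\in F}\psi_{w(g)}(gx)$. By Lemma \ref{near}, $\dv l$ is
nonnegative on $X$, positive on $K$, and zero outside $O$.

Enumerate the Lyapunov fields, and let $l^{(m)}$, $K_m$, $O_m$ be the
objects just constructed. By Theorem \ref{char},
$\bigcup K_m=\bigcup O_m=X\setminus\CR(X)$. Hence
\[
L=\sum_{m=1}^\infty\frac{l^{(m)}}{3^m\big(1+\sum_s\|l_s^{(m)}\|\big)}
\]
has the required properties. \hfill$\square$

\section{From Lyapunov fields to infinite projections}

We begin with a trace formula, which is used for both parts of Theorem
\ref{main}.

\begin{lemma}\label{trace}
Let $O$ be a $G$-space and $\xi\in K^0(O_U)$.\\
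(i) There is $t\in C_c(O)$ with $\tau_*(\Theta\xi)=\int t\,d\mu_\tau$ for
every Radon trace $\tau$ on $A(O)$.\\
(ii) Assume $O$ is an open invariant subset of a compact zero-dimensional
$G$-space $T$, and $\xi$ vanishes in $K^0(T_U)$. Then $t$ can be chosen in
$\LC(O)\otimes\mathbb C$, with $\theta(t)=0$ for every invariant linear
functional $\theta$ on $\LC(T)\otimes\mathbb C$.
\end{lemma}
\noindent{\bf Proof.} (i) Consider the compactly supported functions on
$O_U$ which are smooth along $U$, with all derivatives jointly continuous.
They form a dense $*$-subalgebra $\mathcal D$ of $C_0(O_U)$, and its
matrix algebras are closed under holomorphic functional calculus. So
$\xi=[p]-[p_0]$, where $p_0$ is a scalar projection and $p-p_0$ is a
matrix over $\mathcal D$. Put $P_0=p_0\otimes1_k$ and
$P=P_0+\iota(p-p_0)$. This is a smooth projection valued function on
$\R^{2n}$, equal to $P_0$ outside a compact set. The values of $P-P_0$ are
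matrices over one algebra $\overline{bA(O)b}$ with $b\in C_c(O)_+$, and
$\tau$ is bounded on this algebra. The Chern--Weil formula for the Bott
isomorphism gives
\[
\tau_*(\Theta\xi)=\tau(t),\qquad
t:=c_n\int_{\R^{2n}}\Tr\big(P\,(dP)^{2n}\big).
\]
Here $\Tr$ is the sum of the diagonal entries and $c_n$ is a universal
constant. (Both sides are additive homotopy invariants of $P$, and $c_n$
is chosen so that they agree on the products of the Bott class with
projections.)

By (\ref{j}), the $(a,b)$ block of $P-P_0$ and of its derivatives at $v$
vanishes unless $v\in U_a\cap U_b$. In that case its entries lie in
$C_c(O)u_{g_{ab}(v)}$. Since $g_{ab}g_{bc}=g_{ac}$, the diagonal entries
of $P(dP)^{2n}$ lie in $C_c(O)$, with supports in a fixed compact set.
Hence $t\in C_c(O)$.

(ii) Replace $\mathcal D$ by the subalgebra of those functions which, near
each point, do not depend on the $O$-coordinate. It is again dense and
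closed under holomorphic functional calculus. By compactness, $P$ now
takes its values in a finite-dimensional space of matrices over the
algebraic crossed product
$\mathcal A=(\LC(T)\otimes\mathbb C)\rtimes_{\rm alg}G$. So $t$ is locally
constant.

Adding a constant summand to $p$ and $p_0$ does not change $t$. After
doing so, we can join $p$ to $p_0$ by a path of projections over $T_U$
with constant scalar part. By approximation and functional calculus, the
path can be taken smooth on $U\times[0,1]$, locally independent of the
$T$-coordinate, and equal to $p_0$ outside a compact set. Its image
$\hat P$ under $\iota$ again lies in a finite-dimensional space of
matrices over $\mathcal A$. As $\theta$ is invariant, $\theta\circ E$ is a
trace on $\mathcal A$. Therefore the compactly supported form
$\theta E\Tr\big(\hat P(d\hat P)^{2n}\big)$ on $\R^{2n}\times[0,1]$ is
closed. Stokes' theorem gives $\theta(t)=0$. \hfill$\square$

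\medskip
A Lyapunov field lives on $Y$, while we need an element of $A(X)$. The
following lemma allows us to descend.

\begin{lemma}\label{descent}
Let $X_0\subset X$ be closed and invariant, and let $Y_0=\pi^{-1}(X_0)$.
Then $\pi^*:\HH_1(X_0)\to\HH_1(Y_0)$ is surjective.
\end{lemma}
\noindent{\bf Proof.} Let $\mathcal F=\pi_*\Q$, a sheaf on $X_0$. The
fibres of $\pi$ are compact and zero-dimensional, so the higher direct
images vanish and $\HH_*(Y_0)=\HH_*(X_0,\mathcal F)$. For a finite set
$F\subset G$, let $\mathcal F_F\subset\mathcal F$ be the direct image of
$\Q$ from the quotient of $Y_0$ which retains only $\pi(y)$ and
$(y_g)_{g\in F}$. Put
\[
\mathcal F^m=\sum_{|F|\le m}\mathcal F_F,\qquad
\mathcal R_F=\mathcal F_F\Big/\sum_{F'\subsetneq F}\mathcal F_{F'}.
\]
Then $\mathcal F^0=\Q$ and $\bigcup_m\mathcal F^m=\mathcal F$.

By (\ref{fibre}), the stalk $\mathcal F_x$ is the infinite tensor product
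of the unital algebras $\LC(q^{-1}(gx))$, $g\in G$. Write each of them as
$\Q1\oplus S_g$. Then $\mathcal F_x=\bigoplus_F\bigotimes_{g\in F}S_g$.
This shows that the natural map
\[
\bigoplus_{|F|=m}\mathcal R_F\longrightarrow\mathcal F^m/\mathcal F^{m-1}
\]
is an isomorphism. For $m\ge1$ the group $G$ permutes the summands with
finite stabilizers. Cohomology of the compact space $X_0$ commutes with
direct sums. So each $H^r(X_0,\mathcal F^m/\mathcal F^{m-1})$ is a direct
sum of $\Q G$-modules induced from finite subgroups, and its group
homology vanishes in positive degrees. By (H1),
$\HH_1(X_0,\mathcal F^m/\mathcal F^{m-1})=0$. Induction on $m$ and passage
to the limit give $\HH_1(X_0,\mathcal F/\mathcal F^0)=0$. The long exact
sequence completes the proof. \hfill$\square$

\begin{lemma}\label{class}
Let $h$ be a Lyapunov field with $f=\dv h\ne0$, and let $K$ and $O$ be as
in Lemma \ref{flux}. There are $\kappa\in K_0(A(O))$ and $\delta>0$ such
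that $\kappa$ vanishes in $K_0(A(X))$ and
\begin{equation}\label{positive}
\tau_*(\kappa)\ge\delta\,\mu_\tau(K)
\quad\text{for every Radon trace $\tau$ on }A(O).
\end{equation}
\end{lemma}
\noindent{\bf Proof.} We may assume that $f$ is integer valued. Put
$\hat O=\pi^{-1}(O)$ and $X_0=X\setminus O$. Then $f\in\LC(\hat O)$, and
its class $[f]\in\HH_0(\hat O)$ vanishes in $\HH_0(Y)$. So $[f]$ is the
boundary of a class in $\HH_1(Y_0)$. By Lemma \ref{descent} that class has
the form $\pi^*\zeta$ with $\zeta\in\HH_1(X_0)$. Its boundary
$\eta=\partial\zeta\in\HH_0(O)$ vanishes in $\HH_0(X)$ and satisfies
$\pi^*\eta=[f]$.

These relations already hold in $\HH_0^Z$ for some finite complex $Z$.
Apply (H2) and (H3), and multiply by a suitable integer $m\ge1$. We obtain
$\xi\in K^0(O_U)$ which vanishes in $K^0(X_U)$ and satisfies
$\pi^*\xi=m\,\beta\times[p_f]$. Put $\kappa=\Theta\xi$. By naturality and
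(\ref{ball}), $\kappa$ vanishes in $K_0(A(X))$ and $\pi^*\kappa=m[p_f]$ in
$K_0(A(\hat O))$.

Let $\tau$ be a Radon trace on $A(O)$ and $\mu=\mu_\tau$. If $\varsigma$
is a Borel section of $q$, then $x\mapsto(\varsigma(gx))_{g\in G}$ is an
equivariant Borel section of $\pi$. It lifts $\mu$ to an invariant Radon
measure $\hat\mu$ on $\hat O$. By Lemma \ref{trace}(i), $\tau$ and
$\mu\circ E$ take the same value on $\kappa$. Therefore
\[
\tau_*(\kappa)=(\hat\mu\circ E)_*(\pi^*\kappa)=m\int f\,d\hat\mu
=\frac m{|\Lambda|}\int f_\Lambda\,d\hat\mu\ge\frac m{|\Lambda|}\,\mu(K),
\]
because $f_\Lambda\ge1$ on $\pi^{-1}(K)$. \hfill$\square$

\begin{lemma}\label{infinite}
In the situation of Lemma \ref{class}, assume that $G$ is exact. Then
$A(X)$ is not stably finite.
\end{lemma}
\noindent{\bf Proof.} Put $I=A(O)$. Write $\kappa=[p]-[p_0]$, where $p_0$
is a scalar projection and $p-p_0$ is a matrix over $\overline{bIb}$ for
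some $b\in C_c(O)_+$. Regard $p$ and $p_0$ as matrices over $A(X)$. After
adding an identity block, we may assume that they are equivalent over
$A(X)$ and that both have a diagonal summand $1$. Let $r$ be the rank of
$p_0$.

Choose $c\in C_c(O)$ with $0\le c\le1$ and $c=1$ on
$K\cup{\rm supp}\,b$. Then $c$ commutes with $p$ and $p_0$, and
\begin{equation}\label{func}
\phi(c)(p-p_0)=\phi(1)(p-p_0)\quad\text{for all }\phi\in C[0,1].
\end{equation}
The support of $c$ is covered by finitely many translates of $K$. So by
(\ref{positive}) there is an integer $N\ge1$ with
\begin{equation}\label{N}
N\tau_*(\kappa)\ge(r+2)\,\mu_\tau(\{c>0\})
\quad\text{for all Radon traces }\tau.
\end{equation}
Put $t_i=i/(N+1)$ for $0\le i\le N$, and choose $t_{i-1}<t_i'<t_i$. Define
the following elements of $\Cu(I)$:
\begin{gather*}
x=[c]+\sum_{i=1}^N[p_0(c-t_{i-1})_+],\qquad
x'=[(c-\tfrac12)_+]+\sum_{i=1}^N[p_0(c-t_i')_+],\\
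y=\sum_{i=1}^N[p(c-t_i)_+].
\end{gather*}
Clearly $x'\ll x$.

Let $\lambda$ be a functional on $\Cu(I)$ with $\lambda(y)<\infty$, and
let $\tau$ be the trace given by Proposition \ref{cuntz}(i). Then
$\tau((c-t_N)_+)<\infty$. Each element of $C_c(O)_+$ is dominated by a
finite sum of translates of $(c-t_N)_+$, so $\tau$ is a Radon trace. Put
$m(t)=\mu_\tau(\{c>t\})$. Applying (\ref{func}) to the roots of
$(c-t)_+$, we find for $0\le t<1$ that
\[
\lambda[p_0(c-t)_+]=r\,m(t),\qquad
\lambda[p(c-t)_+]=r\,m(t)+\tau_*(\kappa).
\]
Together with (\ref{N}) this gives
\[
\lambda(y)-\lambda(x)=N\tau_*(\kappa)+r\,m(t_N)-(r+1)\,m(0)\ge m(0).
\]
Also $\lambda(x)\le l\,m(0)$, where $l=Nr+1$. Hence
$(l+1)\lambda(x)\le l\lambda(y)$, and this is trivially true when
$\lambda(y)=\infty$. By Proposition \ref{cuntz}(ii), $kx'\le ky$ for some
$k\ge1$.

We now pass to $\Cu(A(X))$. By (\ref{func}), we have
$p(t_i-c)_+=p_0(t_i-c)_+$; call the class of this element $w_i$. The
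function $(t_i-c)_++(c-t_i')_+$ is invertible, while $(t_i-c)_+$ and
$(c-t_i)_+$ are orthogonal. Therefore
\[
[p_0]\le w_i+[p_0(c-t_i')_+],\qquad w_i+[p(c-t_i)_+]\le[p]=[p_0].
\]
With $w=\sum_iw_i$ we obtain
\[
kN[p_0]+k[(c-\tfrac12)_+]\le kw+kx'\le kw+ky\le kN[p_0].
\]
Since $K\neq\emptyset$, we have $(c-\frac12)_+\ne0$. By Proposition
\ref{cuntz}(iii), the projection $p_0\otimes1_{kN}$ is infinite.
\hfill$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{main}(i).} If $\CR(X)\ne X$, then
Theorem \ref{char} gives a Lyapunov field with nonzero divergence. By
Lemmas \ref{class} and \ref{infinite}, $A(X)$ is not stably finite.
\hfill$\square$

\section{Chain recurrence and stable finiteness}

We first remove the effect of torsion in $G$.

\begin{lemma}\label{free}
If $\CR(X)=X$, then $X$ is a factor of a compact zero-dimensional
$G$-space $T$ on which all finite subgroups act freely and every
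nonnegative coboundary is zero.
\end{lemma}
\noindent{\bf Proof.} For each finite subgroup $H<G$ let
\[
\Omega_H=\{\omega:G\to H\mid\omega(ag)=a\,\omega(g)
\text{ for } a\in H,\ g\in G\},\qquad(s\omega)(g)=\omega(gs).
\]
The group $H$ acts freely on $\Omega_H$. The uniform product measure on
$\Omega=\prod_H\Omega_H$ is invariant, has full support, and takes
rational values on clopen sets. Put $T=Y\times\Omega$. Integration over
$\Omega$ would turn a nonzero nonnegative coboundary on $T$ into one on
$Y$. By Theorem \ref{char} there is none. \hfill$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{main}(ii).} Take $T$ from Lemma
\ref{free}. Since $A(X)\subset A(T)$, it is enough to show that $A(T)$ is
stably finite. Suppose it is not. The defect of a nonunitary isometry is
then a nonzero projection $p$ over $A(T)$ with $[p]=0$ in $K_0(A(T))$.

Put $\varphi=\Tr E(p)\in C(T)_+$ and $O'=G\{\varphi>0\}$. By faithfulness
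of the expectation, the image of $p$ over $A(T\setminus O')$ is zero. By
exactness, $p$ is a matrix over $A(O')$. This ideal is the closure of the
directed union of the ideals $A(GK)$, where $K$ runs over the compact open
subsets of $\{\varphi>0\}$. As $p$ is a projection, it is a matrix over
$A(O)$, where $O=GK$ for one such set $K\neq\emptyset$.

Let $V$ be the quotient of $\LC(T)$ by the coboundaries. Let
$V_O\subset V$ be the image of $\LC(O)$, preordered by the image of
$\LC(O)_+$. The class $[1_K]$ is an order unit of $V_O$, since the
translates of $K$ cover $O$. The class $-[1_K]$ is not positive, for
otherwise $1_K+f$ would be a coboundary for some $f\ge0$. By the
Hahn--Banach theorem there is a positive $\Q$-linear map
$\theta:V_O\to\R$ with $\theta[1_K]=1$. Extend it linearly to $V$, without
regard to positivity. We obtain an invariant linear functional $\theta$ on
$\LC(T)\otimes\mathbb C$. Its restriction to $\LC(O)$ is integration
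against an invariant Radon measure $\mu$ on $O$ with $\mu(K)=1$.

For the Radon trace $\tau=\mu\circ E$ on $A(O)$ we have
\[
\tau_*[p]=\int\varphi\,d\mu\ge\min_K\varphi>0.
\]
On the other hand, Proposition \ref{BC} shows that $[p]=\Theta\xi$ in
$K_0(A(O))$, where $\xi\in K^0(O_U)$ vanishes in $K^0(T_U)$. Lemma
\ref{trace} then gives
\[
\tau_*[p]=\int t\,d\mu=\theta(t)=0.
\]
This contradiction completes the proof. \hfill$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{decomp}.} The field $L$ is given by
Theorem \ref{complete}. By Corollary \ref{internal} and Theorem
\ref{main}(ii), $A(\CR(X))$ is stably finite. If $X'\subset X$ is closed
and invariant and $A(X')$ is stably finite, then Theorem \ref{main}(i)
gives $X'=\CR(X')\subset\CR(X)$. \hfill$\square$

\medskip
The following corollary removes minimality from the coboundary criterion
of \cite{BL,RSi}, for actions of the groups considered here.

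\begin{corollary}
Let $G$ be as in Theorem \ref{main}(ii), and let $X$ be compact, metrizable
and zero-dimensional. Then $C(X)\rtimes_rG$ is stably finite if and only
if no nonzero function $f\ge0$ is a finite sum of functions
$\varphi-\varphi\circ s$ with $\varphi\in C(X,\Z)$ and $s\in G$.
\end{corollary}
\noindent{\bf Proof.} Take $C=X$ and $q={\rm id}$. Then $Y=X$, and
Theorems \ref{char} and \ref{main} apply. \hfill$\square$

\medskip
Following \cite{KN}, an action is {\em residually finite} if for all
$\epsilon>0$ and all finite $F\subset G$ there are a finite $G$-set $J$
and a map $\zeta:J\to X$ with $\epsilon$-dense image such that
$d_X(\zeta(sj),s\zeta(j))<\epsilon$ for $s\in F$ and $j\in J$. The next
corollary removes the dimension hypothesis from the theorems of
Kerr--Nowak and Rainone.

\begin{corollary}\label{freegroup}
For an action of a free group $F_r$, $r<\infty$, on a compact metric space
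$X$, the following are equivalent: (a) the action is residually finite;
(b) $C(X)\rtimes_rF_r$ is MF; (c) $C(X)\rtimes_rF_r$ is stably finite;
(d) $\CR(X)=X$.
\end{corollary}
\noindent{\bf Proof.} The implication (a)$\Rightarrow$(b) is proved in
\cite[Section 3]{KN}, using \cite{HT}. Every MF algebra is stably finite,
and (c)$\Rightarrow$(d) is Theorem \ref{main}(i). Assume (d), and let $F$
consist of $1$ and the free generators. A disjoint union of
$\epsilon$-$F$-chains is again such a chain. So there is one whose points
$x_j$ are $\epsilon$-dense. Let each generator $s$ act on $J$ by
$\sigma_s$, and put $\zeta(j)=z_j(1)$. Then $\zeta(j)$ is within
$\epsilon$ of $x_j$, and $\zeta(sj)=z_j(s)$ is within $\epsilon$ of
$sx_j$. Since $\epsilon$ is arbitrary, (a) follows by uniform continuity.
\hfill$\square$

\medskip
We give an example to show how the relations of $G$ affect chain
recurrence.

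\begin{example}\label{vortex}\rm
Let $X=\Z^2\cup S^1$ be the compactification of $\Z^2$ by directions. The
group $\Z^2$ acts by translations and fixes $S^1$ pointwise. Each single
element acts chain recurrently, because a pseudo-orbit can return along
the circle. More is true: the induced action of $F_2$ is residually
finite. Indeed, take a large square in $\Z^2$, and close up each row and
each column by its own fine path of points in $S^1$. Let each generator
fix the points added for the other one.

Nevertheless, the origin is not chain recurrent for $\Z^2$. Let
$\rho:X\to S^1$ be the continuous map which assigns to $v\in\Z^2$ the
direction of $v-(\frac12,\frac12)$. The angle between $\rho(x)$ and
$\rho(e_ix)$ is at most $\pi/2$. Consider an $\epsilon$-$F$-chain with
$F=\{0,e_1,e_2,e_1+e_2\}$ and small $\epsilon$. Let $a_i(j)\in(-\pi,\pi)$
be the angle from $\rho(z_j(0))$ to $\rho(z_j(e_i))$. The number
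\[
a_1(j)+a_2(\sigma_{e_1}j)-a_1(\sigma_{e_2}j)-a_2(j)
\]
is the total rotation of $\rho\circ z_j$ around the square $F$. It equals
$2\pi$ if $x_j$ is the origin, and $0$ otherwise. Its sum over $j$ is
zero, so no $x_j$ is the origin. Thus $\CR(X)=S^1$.

Consequently $C(X)\rtimes_rF_2$ is stably finite, while $C(X)\rtimes\Z^2$
is not. The latter agrees with a classical fact. This algebra is generated
by the pseudodifferential operators of order zero on the two-torus, where
there are elliptic systems of nonzero index. \hfill$\square$
\end{example}

\section{Extension to noncompact spaces}

Let $X$ now be a noncompact $G$-space, and let $X^+$ be its one-point
compactification. A nonunital $C^*$-algebra is called stably finite if its
unitization is.

\begin{theorem}
Let $G$ be as in Theorem \ref{main}(ii). Then $C_0(X)\rtimes_rG$ is stably
finite if and only if every point of $X^+$ is chain recurrent.
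\end{theorem}
\noindent{\bf Proof.} By Theorem \ref{main}, it is enough to show that
$A(X)$ is stably finite if and only if $A(X^+)$ is. The unitization of
$A(X)$ embeds in $A(X^+)$, which gives one implication. For the other, use
the split exact sequence
\[
0\to A(X)\to A(X^+)\to C^*_r(G)\to0.
\]
Let $p\ne0$ be the defect of an isometry over $A(X^+)$. Since $C_r^*(G)$
has a faithful trace, $p$ is a matrix over $A(X)$. Its class vanishes in
$K_0(A(X^+))$, and hence in $K_0(A(X))$ because the sequence splits. So
$p\oplus1_k$ is equivalent to $1_k$ over the unitization of $A(X)$ for
some $k$, and $A(X)$ is not stably finite. \hfill$\square$

\end{document}
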